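\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\N{\mathbb{N}}
\def\e{\epsilon}
\def\d{\delta}
\def\l{\lambda}
\def\om{\omega}
\def\cS{\mathcal{S}}
\def\cD{\mathcal{D}}
\def\cI{\mathcal{I}}
\def\cO{\mathcal{O}}
\def\cB{\mathcal{B}}
\def\Be{\mathsf{B}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{An exact transference principle for sparse random sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The known transference theorems locate, up to a constant factor, the probability at which results such as Szemer\'edi's theorem and Tur\'an's theorem begin to hold inside a random set. We prove a transference principle that loses no constant. Throughout the critical window, the optimum of an extremal or colouring problem in the random set is determined by the dense statistics of the ground structure, and it equals the optimum in a sparse random block model. It follows that the Szemer\'edi property in $\Z_n$ ($n$ prime) and in $\F_q^n$, the Tur\'an property for strictly balanced hypergraphs, and the robust Ramsey and van der Waerden properties have sharp thresholds whose constants converge. Sometimes the limit can be identified. For instance, if $p=cn^{-2/3}$, then the largest $C_4$-free subgraph of $G_{n,p}$ has the same relative size as the largest independent set in a random 4-uniform hypergraph of average degree $c^3$.
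\end{abstract}

\section{Introduction}

Many classical theorems of extremal combinatorics and Ramsey theory survive when the ground set is replaced by a very sparse random subset. Write $X_p$ for the random subset of $X$ that contains each element independently with probability $p$. Call a set $(\d,k)$-\emph{Szemer\'edi} if each of its subsets of relative density at least $\d$ contains a $k$-term arithmetic progression. The following result is due to Conlon and Gowers \cite{CG} and, independently, Schacht \cite{Sch}.

\begin{theorem}
Let $0<\d<1$, $k\geq3$ and $p=cn^{-1/(k-1)}$. The probability that $(\Z_n)_p$ is $(\d,k)$-Szemer\'edi tends to $0$ if the constant $c>0$ is small enough and to $1$ if it is large enough.
\end{theorem}

There are similar results for Tur\'an's theorem \cite{CG,Sch} and Ramsey's theorem \cite{RR,FRS,CG}, and there are now several general methods for proving them \cite{BMS,ST,ABLM}. In each case the change occurs when a typical element of the random set lies in a bounded number of the relevant configurations. If that number is large, then subsets of the random set behave approximately like subsets of the ground set.

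These methods do not describe what happens for intermediate $c$. Conlon and Gowers close their paper by asking whether their thresholds are sharp. They also point to a second difficulty: a sharp threshold has the form $c(n)n^{-\alpha}$, and nothing obvious prevents $c(n)$ from oscillating. Sharpness has been proved for a number of colouring properties, first by Friedgut, R\"odl, Ruci\'nski and Tetali \cite{FRRT} and most generally by Friedgut, Kuperwasser, Samotij and Schacht \cite{FKSS}. The latter authors ask whether $c(n)$ converges, and Conlon's recent survey \cite{Co} describes this as wide open. The work that we know of inside the window concerns lower tail probabilities \cite{JPPS}, rather than the optimum in a typical random set.

For random constraint satisfaction problems, limits of this kind are obtained by interpolation \cite{BGT}, and this has recently led to the existence of the thresholds for satisfiability \cite{Ca} and hypergraph 2-colouring \cite{Za}. Interpolation needs independent constraints and a convexity inequality. We have neither. The progressions in a random set are completely determined by the set, and the number of progressions is far from being a convex function.

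\subsection{The main results of this paper}

Fix $k\geq3$ and $\l>0$. For a $k$-uniform hypergraph $S$, let $\Delta_j$ be the largest number of edges that contain a given set of $j$ vertices.

\begin{definition}
A \emph{system} is a sequence of triples $(X,S,p)$, where $S$ is a $k$-uniform hypergraph on $X$, such that $p\to0$, $N=p|X|\to\infty$, every vertex has degree $(\l+o(1))p^{1-k}$, and $\gamma=\max_{2\leq j<k}\Delta_jp^{k-j}$ tends to zero faster than any power of $1/\log(1/p)$.
\end{definition}

An \emph{objective} consists of a finite set of colours, a real function $w_1$ of one colour and a symmetric real function $w_k$ of $k$ colours. For $U\subset X$ let
\[\val(U)=\max_\sigma\Big(\sum_{x\in U}w_1(\sigma_x)+\sum_{s\in S[U]}w_k(\sigma_s)\Big),\]
where $\sigma$ ranges over the colourings of $U$, and put $v(S)=\E\val(X_p)/N$. By the Efron--Stein inequality $\val(X_p)$ has variance $O(N)$, so $v(S)$ is also the typical value.

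A finite $k$-uniform hypertree can be mapped randomly into $S$. We send its root to a uniform point and, working outwards, send each edge to a uniform edge through the image of its parent vertex, in a random order. The \emph{statistics} of a colouring of $X$ are the laws of the colourings that it induces in this way on all hypertrees.

\begin{definition}
A system $S'$ \emph{imitates} a system $S$ if, for every sequence of colourings of $X$ with a fixed number of colours, there is a sequence of colourings of $X'$ each of whose statistics is the same up to $o(1)$.
\end{definition}

This is a statement about dense structures only. Our main theorem is that it controls the sparse problem exactly.

\begin{theorem}\label{main}
Let $S$ and $S'$ be systems with the same $k$ and $\l$. If $S'$ imitates $S$, then $v(S')\geq v(S)-o(1)$ for every objective.
\end{theorem}

No relation is assumed between the sizes of the two systems. One consequence is that the dependence between configurations may be ignored. To form the \emph{block model} of $S$, replace each point of $X$ by a class of $M$ vertices and choose $\l M|X|/k$ edges independently, each by picking an edge of $S$ and then one vertex from each of its classes.

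\begin{theorem}\label{block}
If $M$ grows fast enough, then the expected optimum per vertex in the block model is $v(S)+o(1)$. Also, $v(S)\geq v_0-o(1)$, where $v_0$ is the limiting optimum per vertex in the binomial random $k$-uniform hypergraph of average degree $\l$.
\end{theorem}

Next come the results on convergence. In the \emph{arithmetic case}, $X$ is $\Z_n$ with $n$ prime, or $\F_q^n$ with $q$ fixed and of characteristic at least $k$. The configurations are the $k$-term progressions and $p=c|X|^{-1/(k-1)}$.

\begin{theorem}\label{szem}
In the arithmetic case there is a continuous function $g$, strictly decreasing from $1$ to $0$, such that with high probability the largest progression-free subset of $X_p$ has size $(g(c)+o(1))|X_p|$. Thus, the $(\d,k)$-Szemer\'edi property has a sharp threshold at the constant $c=g^{-1}(\d)$.
\end{theorem}

In the \emph{hypergraph case}, $F$ is an $\ell$-uniform hypergraph with $k\geq3$ edges and no isolated vertices. We assume that it is strictly balanced, meaning that $m(F)=(e_F-1)/(v_F-\ell)$ exceeds $m(F')$ for every proper subhypergraph $F'$ with at least two edges. Here $X$ consists of the $\ell$-subsets of $[n]$, the configurations are the copies of $F$, and $p=cn^{-1/m(F)}$.

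\begin{theorem}\label{turan}
In the hypergraph case the same conclusion holds for the largest $F$-free subhypergraph of $X_p$, with a function $g$ that decreases from $1$ to the Tur\'an density of $F$.
\end{theorem}

\begin{theorem}\label{ramsey}
In either case, for every $r\geq2$, the least number of monochromatic configurations in an $r$-colouring of $X_p$, divided by $|X_p|$, converges in probability to a constant. There is $c^*\in(0,\infty)$ such that this constant is zero for $c<c^*$ and positive for $c>c^*$.
\end{theorem}

This falls short of the convergence problem for Ramsey properties as it is posed in \cite{FKSS,Co}. Below $c^*$ we obtain a colouring with $o(|X_p|)$ monochromatic configurations, rather than none.

Finally, for problems that satisfy a Sidorenko inequality we can say what the limit is. Let $\alpha_k(\l)$ be the limiting independence ratio of the binomial random $k$-uniform hypergraph of average degree $\l$.

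\begin{theorem}\label{sid}
Suppose that $\E_{s\in S}\prod_{x\in s}f(x)\geq(\E_xf(x))^k-o(1)$, uniformly over $f:X\to[0,1]$. Then the independence number of $S[X_p]$ is $(\alpha_k(\l)+o(1))N$ with high probability.
\end{theorem}

This applies to even cycles and to $K_{s,t}$ with $s,t\geq2$. For $C_4$, for example, $g(c)=\alpha_4(c^3)$.

\subsection{A preliminary description of the argument}

Suppose that $X_p$ has a good colouring. We cannot copy it to $X'$, but we can copy its local statistics by \emph{planting}, that is, by generating a subset of $X'$ together with a colouring. The planted set has a good colouring by design. The whole problem is to show that it is distributed almost like an ordinary random set.

If it is not, then an observer who sees only the set can learn something about the colouring. In Section \ref{inference} we show that what the observer learns is a stable solution of the belief propagation equations. In Section \ref{cert} we show that a stable solution can be computed locally from the colouring. It can therefore be written on \emph{any} coloured set with the same local statistics, and the result is a labelling that a typical random set is unlikely to admit. The solution might appear to depend on structure that $X'$ has and $X$ lacks, but a symmetry argument shows that it does not. In Section \ref{proof} we change the original random set slightly, so that its local statistics are exactly the planted ones. This puts the forbidden labelling on an almost typical set, which is a contradiction.

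Several ingredients are borrowed. The use of small random restrictions in Lemma \ref{purify} comes from \cite{CG}. Revealing a little information in order to remove correlations goes back to \cite{Mo,RT}; see \cite{CKPZ} for planted models and \cite{KS} for sparse sets. Comparison with a planted model is a method of Achlioptas and Coja-Oghlan \cite{AC}. The entropy in Section \ref{entropy} is the Bethe entropy, which also underlies Bowen's $f$-invariant \cite{Bo}, the large deviation principle of \cite{BC} and the entropy inequalities of \cite{BS}. The local computability of a solution is the endogeny of \cite{AB}, and the coupling in Section \ref{proof} is modelled on Marton's \cite{Ma}.

\subsection{Notation}

It is enough to prove Theorem \ref{main} for limits along an arbitrary non-principal ultrafilter. In Sections \ref{dense}--\ref{proof}, therefore, all limits and all $o(\cdot)$ terms refer to a fixed one. We shall diagonalize freely: if for every $j$ the first $j$ of countably many limiting requirements can be met to within $1/j$, then all can be met exactly by letting $j$ grow slowly.

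We write $H$ for entropy, $I$ for mutual information and $\KL(\cdot\|\cdot)$ for relative entropy. For a random set $U$ with a random labelling $Y$, let $\KL(U)$ be the relative entropy of $U$ with respect to $X_p$, and let
\[\cD(U,Y)=\KL(U)-H(Y|U).\]

A random variable $\zeta$ is \emph{cheap} if $H(\zeta)=o(N)$. Conditioning on it changes these quantities by $o(N)$, and countably many cheap variables can be merged into one by diagonalizing. We also have the following principle.
\begin{itemize}
\item[(C)] With high probability $\zeta$ takes one of $e^{o(N)}$ values. So a statement that fails with probability $e^{-\Omega(N)}$ for each fixed value holds with high probability for $\zeta$. In particular, independent marks still look independent in any local statistic that is chosen using $\zeta$.
\end{itemize}

\section{Dense models for marked random sets}\label{dense}

For each constant $K$, the codegree condition implies that $S[X_{Kp}]$ has on average $o(N)$ pairs of edges with two common vertices and $o(N)$ loose cycles of any given length. It therefore converges locally to a Poisson hypertree. We need to understand such limits when the set carries arbitrary marks.

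A \emph{type space} $\Omega$ consists of a probability measure $\P$ on a compact metric space, together with measures $\cS_\om$ of mass $\l$ on $\Omega^{k-1}$ such that $\P(d\om)\cS_\om$ is symmetric. It defines a Markov assignment of types to the vertices of any hypertree, with root law $\P$ and transition laws $\cS_\om/\l$.

A \emph{feature map} is a map $\phi:X\to[0,1]^\N$ that may depend on a cheap variable. It \emph{realizes} $\Omega$ if the values of $\phi$ on each randomly mapped hypertree converge in law to this Markov assignment. Any feature map can be extended to one that realizes a type space. We simply keep adding the coordinates $x\mapsto\E_{s\ni x}\Phi(\phi(s\setminus x))$, for a countable dense set of continuous functions $\Phi$.

If $\phi$ realizes $\Omega$, then the hypertree with two edges shows that these averages are asymptotically functions of $\phi(x)$. So if an extension of $\phi$ realizes $\Omega'$, then $\cS'_{\om'}$ projects to $\cS_\om$ whenever $\om'$ lies over $\om$. We call a type space with this property an \emph{extension} of $\Omega$, and we pull objects back to it without comment.

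A \emph{configuration} is a random set $U$, contained in a copy of $X_{Kp}$ for some constant $K$, whose elements and edges carry marks from a compact metric space. The marks may depend on $U$ in any way, and each element is also marked with its features. The \emph{limit} of the configuration is the unimodular measure $\nu$ on rooted marked hypertrees given by
\[\nu(\Phi)=\lim N^{-1}\E\sum_{x\in U}\Phi(U,x)\]
for bounded continuous local $\Phi$. We write $o$ for the root and $\nu=\int\nu_\om\,d\P$, where $\om$ is the type of the root. The mass of $\nu_\om$ is the \emph{density} at $\om$.

The \emph{book} of a point $x\notin U$ is the set of edges $s\ni x$ with $s\setminus x\subset U$, together with the marked neighbourhoods of their vertices.

\begin{definition}
A configuration is \emph{pure} if the book of a uniformly random point converges, jointly with the type $\om$ of the point, to a Poisson process of intensity $\cS_\om(d\om_2,\dots,d\om_k)\,\nu_{\om_2}\otimes\dots\otimes\nu_{\om_k}$.
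\end{definition}

A measurable rule on the limit, possibly using independent noise, can be applied to the configuration through continuous local approximations. New marks produced in this way, and subsets selected in this way, inherit purity.

\begin{lemma}\label{purify}
Every configuration becomes pure after a suitable extension of the feature map.
\end{lemma}

\begin{proof}
Let $\Phi$ be a continuous local function with values in $[0,1]$. Put $f(x)=p^{-1}\Phi(U,x)1_U(x)$ and $\mu=p^{-1}1_{X_{Kp}}$, so that $f\leq\mu$. For cheap $\zeta$ let $g=\E(f|\zeta)$. Since $\sum_xI(\zeta;\mu(x))\leq H(\zeta)$, we have $\E\|\E(\mu|\zeta)-K\|_1\to0$, so we may truncate $g$ at $K$.

Among the cheap variables that determine the current features, choose $\zeta$ to maximize the limit of $\E\,\E_x(1+g(x)^2)^{1/2}$. The maximum is attained because cheap variables can be merged. By strict convexity, a cheap refinement of $\zeta$ changes $g$ by $o(1)$ in $L_1$. Therefore
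\begin{equation}\label{model}
\E\,\E_x(f(x)-g(x))\psi(x)\to0
\end{equation}
for every bounded $\psi$ that is determined by a cheap variable. Add $g/K$ to the features. Repeat this countably many times, so that the final feature map realizes a type space and a dense set of local functions $\Phi$ of the final marks has been treated. By \eqref{model}, each $g$ converges to the corresponding $\nu_\om(\Phi)$.

It remains to compute the factorial moments of the book. Each is an average of $f_1(y_1)\cdots f_m(y_m)$, times a function of the type of the centre, over stars with distinct leaves $y_1,\dots,y_m$. We must show that the $f_i$ can be replaced one at a time by the $g_i$. The error in one replacement has the form \eqref{model}, where $\psi(y)$ is the average of the other factors over the stars with $y_i=y$.

Let $\d=\log^{-2}(1/p)$. Define $\hat\psi$ by restricting the remaining functions $f_j$ to a random $\d$-fraction of $U$ and multiplying them by $\d^{-1}$. After rounding the values, $\hat\psi$ is determined by a variable of entropy $O(\d N\log(1/p))$, which is cheap. It is an unbiased estimate of $\psi$. Its mean variance at $y$, whether or not we condition on $y\in X_{Kp}$, is $O(\d^{-m})$ times the expectation of $p^{-l}1_{l\geq1}$. Here $l$ is the number of other leaves shared by two independent stars through $y$.

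Build the second star one edge at a time. An edge with $i\geq1$ shared leaves contributes $O(\Delta_{i+1}p^{k-1-i})$. This is $O(\gamma)$ unless $i=k-1$, when it is $O(1)$. That case cannot occur for the edge through $y$. For a later edge it requires the centre to be one of $O(\Delta_{k-1})$ points, which has probability $O(\Delta_{k-1}\Delta_2p^{k-1})=O(\gamma^2)$. So the variance is $O(\d^{-m}\gamma)=o(1)$. The same calculation bounds $\psi$ in $L_2$. We may therefore replace $\psi$ by a truncation of $\hat\psi$ and apply \eqref{model}.
\end{proof}

\begin{lemma}\label{sprinkle}
Let $V$ be a copy of $X_{Kp}$ with independent marks, independent of the configuration $U$, and suppose that $U\cup V$ is pure. Then the following hold in the limit.
\begin{enumerate}
\item[(i)] The tree at an element of $V$ is distributed as the book of a random point.
\item[(ii)] Given a component of $U$ with its marks, the edges that meet $V$, together with the trees behind them, are attached to its vertices as independent Poisson processes whose intensities depend only on the type.
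\end{enumerate}
\end{lemma}

\begin{proof}
Let $V'$ be a random $\d$-fraction of $V$. Given everything else, it is a binomial set. So by (C) the books of its elements in $U\cup(V\setminus V')$ have the same statistics as the books of all points. By (C) again, its elements are typical of $V$. Letting $\d\to0$ proves (i).

By (i) and purity, the $k$ branches at an edge that meets $V$ are independent given the types, and each is distributed as a whole rooted tree. By unimodularity this is the Mecke equation for the point process in (ii), which characterizes the Poisson process.
\end{proof}

\begin{lemma}\label{realize}
Every type space is realized by some system.
\end{lemma}

\begin{proof}
Suppose first that $\Omega$ is finite. Take $M^2$ vertices, divide them into classes in proportion to $\P$, and let $p=1/M$. Choose edges independently, with probabilities of order $M^{1-k}$ that depend only on the classes, so that the expected degrees are given by $M^{k-1}\cS_\om$. By Chernoff's inequality this is a system with high probability. We call it a \emph{block system}.

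A union bound shows that the number of edges across any $k$ vertex sets is within $o(|S|)$ of its expectation. By induction on the hypertree, the statistics of any colouring are therefore determined up to $o(1)$ by the proportions of the colours in each class. In particular, $\Omega$ is realized.

For general $\Omega$, use its quotients by a generating sequence of finite partitions, and let $M$ grow fast. The statistics converge by the martingale convergence theorem.
\end{proof}

\section{An entropy bound and planted configurations}\label{entropy}

From now on we work with configurations of bounded degree, say at most $d$. Unless we say otherwise they have density 1 at every type.

\subsection{Schemes}

A \emph{slot} is a pair $(x,s)$ with $x\in s\in S[U]$. A \emph{labelling} $Y$ gives a colour to each element and a \emph{symbol} to each slot, both from finite sets. The \emph{tag} $Y_s$ of an edge is the tuple of its $k$ symbols. The \emph{label} of an element is its colour $c$ together with the multiset $n$ of its symbols. We write $Y_x$ for the colour of $x$ together with the tags of all edges through $x$.

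The \emph{scheme} of a labelled limit is a pair $(\pi,\beta)$. Here $\pi_\om$ is the law of the label of a vertex of type $\om$, and $\beta_s(\tau)$ is the density, with respect to $\P\cS$, of the edges with types $s$ and tag $\tau$. Let $b_\om(\tau)$ be the mean number of slots with symbol $\tau$ at a vertex of type $\om$, and let $\bar d$ be the mean degree. The scheme is \emph{soft} if $\beta$ is bounded above and below by positive constants.

A scheme has a \emph{Markov process}, which is generated outwards from the root. Each slot is completed to an edge, with the other types and symbols chosen in proportion to $\beta\cS_\om$. Each new vertex receives a label from $\pi$, weighted by the number of slots that carry its symbol.

The \emph{cost} of a scheme is
\[\cI=\E_\om\KL(\pi_\om\|\mathrm{Po}(b_\om))+\frac1k\,\E_\om\int\Big(1+\sum_\tau(\beta_s(\tau)\log\beta_s(\tau)-\beta_s(\tau))\Big)\cS_\om(ds).\]
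In the first term, the reference measure gives the symbols independent Poisson multiplicities and is counting measure on the colours. For fixed alphabets, $\cI$ is a continuous function of the scheme.

The \emph{Bethe entropy} of a labelled limit is
\[\Be(Y)=H(Y_o\,|\,\text{typed star of }o)-\frac{k-1}{k}\,\bar d\;H(Y_s\,|\,\text{types of }s).\]
Here $s$ is a typical edge, and edges and vertices are listed in a random order.

To relate the two quantities, let each symbol record the whole tag of its edge, as well as the cells of its vertices in a finite partition of $\Omega$. This does not change the second term of $\cI$. As the partition is refined, the first term increases to the relative entropy of the typed and tagged star with respect to a Poisson process of intensity $\beta\cS_\om$. By the chain rule, the cost tends to
\begin{equation}\label{costbethe}
\cI^\circ-\Be(Y),
\end{equation}
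where $\cI^\circ\geq0$ depends only on the unlabelled typed limit. For a Markov process the refinement changes nothing, so $\cI=\cI^\circ-\Be(Y)$.

\subsection{Histories}

Give the elements birth times in $[0,1]$, and let $U_t$ be the set of those born by time $t$. A \emph{birth} records a new element, its label and the tags of the edges in its book. A slot is \emph{open} until its edge is complete, and $o_y$ denotes the multiset of open symbols at $y$. A birth is \emph{possible} if it uses only open slots and agrees with its own label. The sequence of births is the \emph{history}.

Let $r$ be a function of the time, the current book and the birth. Call it \emph{admissible} if it is local and continuous, vanishes on impossible births, and is bounded above and below on possible ones. Let $P_r$ be the process in which each birth at a vacant point occurs at rate $pr$. For a timed configuration put
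\[\Lambda_t(r)=\lim N^{-1}\E\sum_{\text{births by time }t}\log r-\int_0^t(\bar r-1)\,dt',\]
where $\bar r$ is the limiting mean, over a random point, of the sum of $r$ over all births. We define $\cD$ for a history as before, with reference to births at rate $p$. If the times are independent and uniform, this changes $\cD$ by $o(N)$. The formula for the likelihood of a jump process gives
\begin{equation}\label{girsanov}
\cD(\text{history up to }t)=\KL(\text{history up to }t\,\|\,P_r)+N\Lambda_t(r)+o(N),
\end{equation}
where we condition throughout on the cheap variable behind the features.

In particular, if $\cD=O(N)$, then $\Lambda$ is bounded above. The limiting law of a birth and its book then has a density $\rho^*$ with respect to the law of the book of a random point. We call $\rho^*$ the \emph{local intensity}. The supremum of $\Lambda_t$ over admissible functions is $\Lambda_t(\rho^*)$, and by approximation $\Lambda_t(r)\leq\Lambda_t(\rho^*)$ for every $r$ for which it is defined.

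For the Markov process with independent uniform times we can write the local intensity down. Let $u=t^{k-1}$ and $n!=\prod_\tau n(\tau)!$. Let $o_x$ be the multiset of slots that the new element $x$ leaves open. The intensity is
\begin{equation}\label{rule}
\rho=e^{u\l}\,\pi_\om(c,n)\,(1-u)^{|o_x|}\frac{n!}{o_x!}\prod_{s}\Bigg(\frac{\beta_s(\tau_s)}{b_\om(\tau_{s,x})}\prod_{y\in s\setminus x}\frac{o_y(\tau_{s,y})}{(1-u)\,b_{\om_y}(\tau_{s,y})}\Bigg),
\end{equation}
where $s$ ranges over the book of $x$ and $\tau_s$ is the tag of $s$. Indeed, each slot of $x$ is filled at birth with probability $u$, and the vertices that fill it are weighted by their open slots. We call $\rho$ the \emph{rule} of the scheme. If the scheme is soft, then $\rho$ is bounded on $[0,t_1]$ for each $t_1<1$.

We can regard $U_t$ as a labelled configuration of density 1, by treating the open slots as part of the colours and replacing $p$, $N$ and $\l$ by $tp$, $tN$ and $u\l$. Let $\cI_t$ be the cost of its scheme.

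\begin{lemma}\label{firstmoment}
Let $(U,Y)$ be pure, with independent uniform times, and let $\rho$ be the rule of its scheme. Then $\bar\rho=1$ and $\Lambda_t(\rho)=t\cI_t$. Consequently $\cD(U,Y)\geq N\cI-o(N)$ and
\[\cD(U,Y)\geq N(\cI^\circ-\Be(Y))-o(N).\]
\end{lemma}

\begin{proof}
The mean of $o_y(\tau)$ at type $\om$ is $(1-u)b_\om(\tau)$. By purity, $\bar\rho$ depends only on these means and on the density. So it equals 1, as it does for the Markov process.

Now sum $\log\rho$ over the births up to time $t$. The factors $n!/o_y!$ at the birth of $y$ and $o_y(\tau)$ at later births telescope to $n!/o_y!$, evaluated at time $t$. Each filled slot contributes one factor $1/b$ and each complete edge one factor $\beta$. The remaining terms contribute
\[\int_0^t\big(u\l+\bar d(1-u)\log(1-u)-(k-1)\bar d\,u\log(1-u)\big)\,dt'
=t\Big(\frac{u\l}{k}+\bar d(1-u)\log(1-u)+\frac{k-1}{k}\bar d\,u\Big).\]
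At time $t$, a vertex with open slots $o$ and filled slots $n'=n-o$ has probability $\pi_\om(c,n)\frac{n!}{n'!\,o!}u^{|n'|}(1-u)^{|o|}$. The edge density is still $\beta$, and the mean numbers of filled slots are $ub_\om$. Substituting these into the definition of the cost gives exactly the total above.

The first inequality now follows from \eqref{girsanov}. The second follows by refining the symbols as in \eqref{costbethe}.
\end{proof}

\begin{lemma}\label{unique}
Fix a soft scheme and $t_1<1$. A pure timed configuration on $[0,t_1]$ with local intensity $\rho$ converges to the Markov process with independent uniform times. Each open slot is filled at rate $u'/(1-u)$, whatever other marks surround it.
\end{lemma}

\begin{proof}
The rule involves earlier elements only through their types and, linearly, through their open slots. By purity, the trees at different vertices of a book are independent. So the current densities of elements and of open slots determine three things: the rate at which each label is born, the rate at which a given open slot is filled, and the law of the edge that fills it. These densities therefore satisfy a closed, locally Lipschitz system of differential equations in $L_\infty(\Omega)$, which has only one solution.

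Now consider a finite timed labelled subtree, with a specification of the open slots at its vertices. When its last element is born, its density is determined by $\rho$ and by the densities of the smaller subtrees that this element joins. Afterwards it changes only as open slots are filled, at known rates. By induction on the size of the subtree, the whole limit is determined. The Markov process satisfies the same relations, with the stated rate of filling.
\end{proof}

\begin{lemma}\label{plant}
Fix a soft scheme over $\Omega$ and $t_1<1$. Any system that realizes $\Omega$ has a labelled configuration, with open slots and with independent uniform times in $[0,t_1]$, that has the following properties.
\begin{enumerate}
\item[(a)] Its limit is the Markov process over every extension for which it is pure.
\item[(b)] $\cD(U_t,Y_t)=Nt\cI_t+o(N)$ for each $t\leq t_1$.
\item[(c)] The intensity of its births, given the entire past, differs from $\rho$ by $o(1)$ in $L_1$.
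\end{enumerate}
\end{lemma}

In (c), as elsewhere, $\rho$ is evaluated on the finite system through admissible approximations. We call such a configuration \emph{planted}.

\begin{proof}
Run $P_r$, where $r$ is admissible and tends slowly to $\rho$. The rates are bounded, so the result lies in a copy of $X_{Kp}$. By (C) and martingale concentration, its local intensity is $\rho$ over any extension. So (a) follows from Lemma \ref{unique}, and $\cD=Nt_1\cI_{t_1}+o(N)$ by \eqref{girsanov}.

Now forget the times and draw them again independently. This does not increase $\cD$ and does not change the limit. By \eqref{girsanov} the new history has relative entropy $o(N)$ with respect to $P_r$, provided $r$ tends to $\rho$ slowly enough. This gives (b) and (c).
\end{proof}

\section{Inference in a planted configuration}\label{inference}

In this section and the next we fix a soft scheme over $\Omega$ and times $t<t_1<1$. We write $(U,Y)$ for a planted configuration at time $t$, rescaled to have density 1. Its limit is the Markov process of a soft scheme, whose cost we call $\cI$, and
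\begin{equation}\label{planteddiv}
\KL(U)=N\cI+H(Y|U)+o(N).
\end{equation}
Our task is to understand $H(Y|U)$.

\emph{Pin} each element $x$ independently with probability $\theta$, and reveal $Y_x$ if $x$ is pinned. Let $\cO=\cO_\theta$ consist of $U$, the features for $\Omega$, the pins and what they reveal. For any information $\mathcal F$ that includes $U$, let $E(\mathcal F)$ be $N^{-1}$ times the expected sum over $x\in U$ of the entropy of $Y_x$ given $\mathcal F$. Put
\[h(\theta)=\lim N^{-1}H(Y|\cO_\theta).\]
Submodularity of entropy shows that $h$ is convex. Wherever it is differentiable, $\lim E(\cO_\theta)=-(1-\theta)h'(\theta)$.

\begin{lemma}\label{stable}
Suppose that $h$ is differentiable at $\theta$. For every $\e>0$ there is $\eta>0$ such that $E(\cO)-E(\cO,\xi)\leq\e+o(1)$ whenever $I(Y;\xi|\cO)\leq\eta N$.
\end{lemma}

\begin{proof}
Pin a further $\d$-fraction of the elements. By the chain rule, the entropy of the new data given $\cO$ is at least $\d NE(\cO_{\theta+\d})$. Given $\cO$ and $\xi$ it is at most $\d NE(\cO,\xi)$. Hence $E(\cO,\xi)\geq E(\cO_{\theta+\d})-\eta/\d$. Now choose first $\d$ and then $\eta$.
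\end{proof}

By Pinsker's inequality, such a $\xi$ hardly changes the conditional law of a typical $Y_x$.

Pin the vertices of the Markov process in the same way. Call its shape, its types, its pins and the pinned data \emph{visible}. A \emph{fixed point} assigns to each slot a random probability vector $m_{x\to s}$, called a \emph{message}, with two properties.
\begin{itemize}
\item Given the types, labels and pins in a finite subtree, the messages that enter it are independent. The law of each depends only on the type, pin and symbol at its slot.
\item The message $m_{x\to s}$ is the conditional law of the symbol at $(x,s)$, given the visible data in the branch behind that slot down to any depth, and the messages that enter at that depth.
\end{itemize}
Thus, each message is computed from those behind it by Bayes's rule. Let $\mu_o$ and $\mu_s$ be the conditional laws of $Y_o$ and $Y_s$ given the visible data and the messages. With the same conditioning, define
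\[\cB=\E H(\mu_o)-\frac{k-1}{k}\,\E\sum_{s\ni o}H(\mu_s),\qquad\chi=\E\sum_{v\neq o}I(Y_o;Y_v).\]

\begin{lemma}\label{fixed}
Suppose that $h$ is differentiable at $\theta$. Then there is a fixed point over some extension of $\Omega$ such that
\begin{enumerate}
\item[(i)] $\E H(\mu_o)=-(1-\theta)h'(\theta)$;
\item[(ii)] $\cB\geq h(\theta)$;
\item[(iii)] if $h'(\theta+\alpha)-h'(\theta)=O(\alpha)$ as $\alpha\downarrow0$, then $\chi<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in U$, let $\mu_x$ be the law of $Y_x$ given $\cO$. Let $M_x(\tau)$ be the expected number of open slots with symbol $\tau$ under $\mu_x$. Purify the configuration with these marks. The features are cheap, so by Lemma \ref{stable} the limiting $Y_o$ has law $\mu_o$ even when the types are given.

Consider the following experiment. Generate the star of a vertex in the Markov process, and pin its centre with probability $\theta$. For each of the other slots in the star, independently draw a pin and a vector $M$, with the law found at a typical open slot of the same type and symbol. The likelihood of $M$ for the symbol $\tau$ is proportional to $M(\tau)/b_\om(\tau)$. So the posterior law of the labels on the star is proportional to \eqref{rule} with each $o_y$ replaced by $M_y$, restricted to the labels that agree with the pins. We claim that the type, pin, labels and posterior of the centre have the same joint law as in the limit of $U$.

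To see this, choose $t'\in(t+\d,t+2\d)$ at which Lemma \ref{plant}(c) holds with error $o(1)$, and let $\cO'$ be what is observed at time $t'$. Write $o_\d(1)$ for a quantity whose limit tends to zero with $\d$. The births after $t$ carry information $O(\d N)$ about $Y$. By Lemma \ref{stable}, the marginals at times $t$ and $t'$ differ on average by $o_\d(1)$.

Moreover, given $\cO'$, the labels at the vertices of a typical book are independent up to $o_\d(1)$. Indeed, let $Y^1$ and $Y^2$ be independent samples given $\cO'$, and let $\Phi_y$ be bounded functions of $Y_y$ with conditional mean zero. The square of $\E(\prod_y\Phi_y|\cO')$ is the conditional expectation of $\prod_y\Phi_y(Y^1)\Phi_y(Y^2)$. After purification, the average of this over books factorizes. Each factor is $o_\d(1)$, by Lemma \ref{stable} with $\xi$ consisting of $\cO'$, $Y^2$ and the new features.

Now take a random element born in $(t,t']$. Since the times are independent and uniform, we may suppose that it was born at time $t'$. Given the rest of the history, which determines the features chosen at time $t$, its position and labels have density $\rho+o(1)$. By purity and the last two paragraphs, its type, labels and posterior are within $o_\d(1)$ of the outcome of the experiment. On the other hand, the elements born in $(t,t']$ form a random subset of $U_{t'}$ that is independent of the marginals at time $t'$. By (C) they are typical of $U_{t'}$, and hence of $U$ up to $o_\d(1)$. This proves the claim.

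In the Markov process, the branch behind a filled slot is distributed as the tree at an open slot of the same type and symbol. So the claim implies that the law of $M$ is reproduced by one step of Bayes's rule. Kolmogorov's extension theorem now gives a fixed point, with $m=M/\sum_\tau M(\tau)$ at unpinned vertices, and (i) holds.

For (ii), take $K$ independent samples of $Y$ given $\cO$, regard them as a single labelling, and purify. Since $\KL(U)=O(N)$, Lemma \ref{firstmoment} gives
\[Kh(\theta)\leq\Be(Y^1,\dots,Y^K)+O(1).\]
The vertex term of $\Be$ is at most $K\,\E H(\mu_o)+O(\log K)$, as we see by first revealing the empirical distribution of the $K$ samples. The edge term is subtracted, so we need a lower bound for it. Apply Lemma \ref{stable} to each sample, with $\xi$ consisting of the other samples and the features. This shows that in the limit the $K$ tags of an edge are independent with law $\mu_s$, given $\mu_s$ and the types. Their entropy is therefore at least $K\,\E H(\mu_s)$. Divide by $K$ and let $K\to\infty$.

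For (iii), carry out the construction simultaneously at $\theta$ and at a sequence of points of differentiability $\theta+\alpha$, using nested pins. The messages for $\theta$ are then noisy versions of those for $\theta+\alpha$. Let $\Psi_L(\alpha)$ be the entropy of $Y_o$ given the following: the visible data to depth $L$, with pins of density $\theta+\alpha$ away from the root and none at the root, and boundary messages for $\theta$. Then $\Psi_L(0)=-h'(\theta)$ and $\Psi_L(\alpha)\geq-h'(\theta+\alpha)$. So $-\Psi_L'(0)$ is bounded independently of $L$. But $-(1-\theta)^2\Psi_L'(0)$ is the part of $\chi$ that comes from the vertices $v$ inside the ball.
\end{proof}

\section{Turning the posterior into a labelling}\label{cert}

The messages are real vectors, whereas Lemma \ref{firstmoment} concerns finite labellings. Rounding them costs entropy, and we have to recover almost all of it. We do so by labelling each slot with enough of the branch behind it to predict its rounded message.

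\begin{lemma}\label{certificate}
Consider a fixed point with $\chi<\infty$. Its messages are measurable functions of the typed, labelled and pinned tree. For every $\e>0$ there are a number $e$ and a randomized rule that produces a labelling $W$ with the following properties.
\begin{enumerate}
\item[(a)] $W$ records the pins and what they reveal. On any configuration whose limit is the Markov process, $H(W|U,Y)=eN+o(N)$.
\item[(b)] $\Be(W)\leq\Be(Y)-\cB+e+\e$.
\item[(c)] The law of $Y_o$ given $W_o$ and the typed star is on average within $\e$ of $\mu_o$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a slot $(o,s)$. For a slot $(y,s')$ at depth $L$ behind it, let $\osc_y$ be the largest change in $m_{o\to s}$ that can be caused by changing $m_{y\to s'}$ alone. Let $v$ be the vertex of $s'$ nearest to $o$. If $s'$ has a pinned vertex, then its tag is visible and we may take $\osc_y=0$. Otherwise, since the scheme is soft, the change multiplies the posterior by a function of the symbol at $(v,s')$ that is bounded above and below. By Pinsker's inequality, $\osc_y^2$ is then at most a constant times the posterior mutual information between this symbol and the one at $(o,s)$. By softness again, the bound changes only by a constant factor if we include in the posterior the rest of the tree beyond an edge $s$ with no pinned vertex. Since $\chi<\infty$, it follows that
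\[\e_L:=\E\sum_y\osc_y^2\to0\qquad\text{as }L\to\infty.\]

Given the types, labels and pins to depth $L$, the messages at depth $L$ are independent. By the Efron--Stein inequality, the conditional variance of $m_{o\to s}$ is $O(\e_L)$. This proves the first assertion.

Let $1/\d$ be an integer. At each slot form a \emph{seed} by rounding each coordinate of the message to an adjacent multiple of $\d$, independently and so as to preserve the mean. Let $\hat m$ be the result of applying Bayes's rule with the seeds at depth $L$ in place of the messages. By softness, this map has bounded second derivatives, and its first derivatives in the message at $y$ are $O(\osc_y)$. The rounding errors are conditionally independent with mean zero, so
\[\E\|\hat m-m_{o\to s}\|^2=O(\d^2\e_L)+O_L(\d^4).\]
If $L$ is large and then $\d$ is small, $\hat m$ therefore locates the message to within a small fraction of $\d$, with probability close to 1. Random roundings of the two can be coupled so that their difference, in units of $\d$, has small second moment. Thus, for any prescribed $\e'>0$, we can arrange that
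\begin{equation}\label{predict}
H(\text{seed}\,|\,\text{visible data and seeds behind it, to depth }L)\leq H(\text{seed}\,|\,m_{o\to s})+\e'.
\end{equation}
By martingale convergence, this remains true if the types are replaced by their cells in a fine enough finite partition.

Let the symbol $W_{x\to s}$ be the branch of depth $L$ behind $(x,s)$, marked with the cells, the pins, the pinned data, and the seeds of all messages directed towards $s$, including the seed at $(x,s)$. Let the colour of $x$ be its pin and pinned data. Put
\[e=H(\text{pin})+\E\sum_{s\ni o}H(\text{seed}\,|\,m_{o\to s}).\]
Then (a) holds. Property (c) holds for small $\d$, since $\mu_o$ is a continuous function of the messages that enter the star.

The $k$ symbols of $W$ on an edge are conditionally independent given its types and its $Y$-tag. The symbols that enter a star are conditionally independent given its types and $Y_o$. So their contributions to the two terms of $\Be(Y,W)-\Be(Y)$ cancel. What remains is the entropy of the pin at $o$ and of the outgoing symbols, given the incoming ones. The outgoing symbols contain nothing new except their own seeds. Hence, by \eqref{predict},
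\[\Be(Y,W)-\Be(Y)\leq e+d\e'.\]

On the other hand,
\[\Be(Y,W)-\Be(W)=H(Y_o\,|\,W_o,\text{types})-\frac{k-1}{k}\,\bar d\,H(Y_s\,|\,W_s,\text{types}).\]
The first entropy is at least $\E H(\mu_o)$, since $W$ is generated from the visible data and the messages. The second tends to the mean of $H(\mu_s)$ as $\d\to0$, since $W_s$ determines the $k$ messages on $s$ to within $\d$. So the difference is at least $\cB-\e'$ for small $\d$. Subtracting gives (b).
\end{proof}

We record two consequences. Let $(\tilde U,\tilde Y)$ be any pure configuration, in any system, whose limit is the Markov process over an extension of the type space of the fixed point. Write $\tilde N$ for the size parameter of that system. Applying Lemma \ref{firstmoment} to $W$, and letting $\e\to0$, gives
\begin{equation}\label{lower}
\KL(\tilde U)=\cD(\tilde U,W)+H(W|\tilde U)\geq\tilde N(\cI+\cB)-o(\tilde N).
\end{equation}
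If instead $(U,Y)$ is planted over such an extension, then
\begin{equation}\label{cheapW}
H(Y|U,W)=\cD(U,W)-\cD(U,Y)+H(W|U,Y)\geq N(\cB-\e)-o(N).
\end{equation}

The fixed point of Lemma \ref{fixed} lives on an extension of $\Omega$, which another system need not realize. The next result removes this difficulty.

\begin{proposition}\label{universal}
Let $(U,Y)$ be planted over $\Omega$ in any system. Let $(\tilde U,\tilde Y)$ be a pure configuration in any system whose limit is the same Markov process, over an extension of $\Omega$. Then
\[\KL(U)/N\leq\KL(\tilde U)/\tilde N+o(1).\]
\end{proposition}

\begin{proof}
Let $G(\theta)$ be the supremum of $h(\theta)$ over all systems that realize $\Omega$ and all planted configurations in them. This is a convex function. Choose a small $\theta$ at which it is twice differentiable. The supremum at $\theta$ is attained, by diagonalization.

For any maximizer, the convex function $h$ touches $G$ from below at $\theta$. It follows that $h'(\theta)=G'(\theta)$ and that the hypothesis of Lemma \ref{fixed}(iii) holds. We obtain a fixed point over an extension $\Omega'$, with
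\[\cB\geq G(\theta),\qquad\E H(\mu_o)=-(1-\theta)G'(\theta),\qquad\chi<\infty.\]
We shall show that it depends only on the types in $\Omega$.

Let $\Omega''$ be the type space whose vertex and edge measures are the relatively independent products, over $\Omega$, of two copies of those of $\Omega'$. It extends $\Omega'$ in two ways. Its Markov process therefore carries two copies of the fixed point, with marginals $\mu_o^1$ and $\mu_o^2$. By Lemma \ref{realize} some system realizes $\Omega''$. Plant the scheme in it, and form the two labellings $W^1$ and $W^2$ using the same pins.

By \eqref{cheapW}, $H(Y|\cO,W^j)\geq N(G(\theta)-\e)-o(N)$ for every $\e$. So this configuration is also a maximizer, and $I(Y;W^j|\cO)\leq\e N+o(N)$. By Lemma \ref{stable}, $E(\cO,W^j)$ tends to $E(\cO)$ as $\e\to0$. Also $\lim E(\cO)=\E H(\mu_o^j)$, since both sides equal $-(1-\theta)G'(\theta)$.

Consider three posteriors for a typical $Y_x$: given $\cO$, given $(\cO,W^j)$, and given only $W^j$ and the types on the star of $x$. The second refines the other two. By Lemma \ref{certificate}(c), all three have nearly the same mean entropy. Pinsker's inequality shows that they are close to each other. Thus both $\mu_o^1$ and $\mu_o^2$ are arbitrarily close to the posterior given $\cO$, and so $\mu_o^1=\mu_o^2$ almost surely.

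By Lemma \ref{certificate}, $\mu_o^j$ is a function of the $j$th copy of the types, the labels and the pins. Given the types in $\Omega$, the labels and the pins, the two copies are independent. So $\mu_o$ is a function of the types in $\Omega$, the labels and the pins alone. The messages were obtained from $\mu_o$ by weighting by open slots, so the same is true of them. Bayes's rule involves only the types in $\Omega$. We therefore have a fixed point over $\Omega$, with the same $\cB$ and $\chi$.

The pins reveal $O(\theta N)$ bits. So by \eqref{planteddiv} and \eqref{lower},
\[\KL(U)/N\leq\cI+G(\theta)+O(\theta)+o(1)\leq\KL(\tilde U)/\tilde N+O(\theta)+o(1).\]
Now let $\theta\to0$.
\end{proof}

\section{Proof of the transference principle}\label{proof}

To use Proposition \ref{universal} we need a nearly typical set $\tilde U$ with an exactly Markov labelling that encodes a nearly optimal colouring. Fix $\e>0$. We shall choose parameters in the order $d$, $z$, $t$, $t_0$, $\eta$, the scheme, $\kappa$, $t_1$.

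\subsection{Choosing the scheme}

Let $U$ be obtained from $X_p$ by deleting the elements of degree greater than $d$. By Lemma \ref{sprinkle}(i), the typed limit of $X_p$ is always the Poisson hypertree. So the density $a$ of $U$ is the same at all types, and so is its density of edges. Moreover $a\to1$ as $d\to\infty$.

Replace $p$ by $ap$, so that $U$ has density 1. Comparing the entropy of $X_p$ with those of $U$ and of the deleted set shows that $\KL(U)$ is at most $-a\log a-(1-a)\log(1-a)+o(1)$ times the original $N$. We take $d$ large enough that $\KL(U)\leq\e N$ and that the deletion changes the mean of $\val$ by at most $\e N$.

Choose a colouring $\sigma$ of $U$ from the Gibbs measure, with weights $\exp(z\cdot\text{objective})$. For large $z$ its mean objective is within $\e N$ of the optimum.

Suppose that $(U,\sigma)$ is pure over some type space. Given a radius $R$ and a finite partition of the types, define a labelling called a \emph{recoding}. It keeps the colours, and the symbol at $(x,s)$ records the branches of depth $R$ at all the vertices of $s$, with their colours and cells and with $x$ distinguished. By induction on the depth, the symbols in the Markov process of a recoding describe its actual neighbourhoods. In particular, its coloured balls of radius $R$ have the same law, given the type of the root, as those of $U$.

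By Lemma \ref{firstmoment}, every recoding has cost at most $\KL(U)/N+o(1)$. Let $\cI^*$ be the supremum of these costs, over all feature maps, radii and partitions. Choose a recoding, over a type space $\Omega$, of cost at least $\cI^*-\eta$. Obtain $Y$ from it by replacing each tag by a uniformly random one with probability $\kappa$. The scheme of $Y$ is soft, and for small $\kappa$ its cost $\cI$ is at least $\cI^*-2\eta$. Let $\rho$ be its rule.

\begin{lemma}\label{almost}
Give $(U,Y)$ independent uniform times. Over any extension of $\Omega$ for which it is pure, its local intensity satisfies $\int_0^1\|\rho^*-\rho\|_1\,dt\leq3\sqrt\eta$.
\end{lemma}

\begin{proof}
We have $\bar\rho=1$ and $\Lambda_1(\rho)=\cI$, and these statements involve only the types in $\Omega$. Hence $\Lambda_1(\rho^*)-\cI$ is the relative entropy of $\rho^*$ with respect to $\rho$. By Pinsker's inequality it is enough to show that $\Lambda_1(r)\leq\cI^*$ for every admissible $r$.

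Let $Y'$ be a recoding over the extension, with a much larger radius and a much finer partition than $r$ and $Y$ require. Take its Markov process, form $Y$ from the colours, and add times. The value of $\Lambda_1(r)$ is then almost the same as for $U$, because it depends only on the law of coloured balls given the type of the root.

Add a little noise to make the scheme of $Y'$ soft, and plant it up to a time close to 1. This gives a coloured set $(U',\sigma')$ for which $\Lambda_1(r)$ is still almost the same. In it, the labelling $Y'$ is determined by $(U',\sigma')$ and the features, apart from an arbitrarily small entropy per element. By \eqref{girsanov} and Lemma \ref{plant}(b), up to arbitrarily small errors,
\[\Lambda_1(r)\leq\frac{\cD(U',Y)}N\leq\frac{\cD(U',\sigma')}N\approx\frac{\cD(U',Y')}N\approx\cI(Y')\leq\cI^*.\qedhere\]
\end{proof}

\subsection{Making the labelling exactly Markov}

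Let $t_0<t_1<1$, and let $K$ bound the total rate of births under $\rho$ on $[0,t_1]$. Let $V$ be an independent Poisson process of \emph{candidates}, with rate $Kp$ at each point, each carrying a uniform random number. Purify $(U,Y)$ together with $V$, and let $\rho^*$ be the local intensity of $(U,Y)$ over the resulting extension.

We build a history $(\tilde U,\tilde Y)$ on $[0,t_1]$. Call a point \emph{clean} at a time before $t_0$ if the following hold: it is vacant in both histories, it has the same book in both, and every element of that book has the same label and open slots in both. After time $t_0$ no point is clean. The construction has two parts.
\begin{itemize}
\item A birth of $U$ at a clean point is copied to $\tilde U$ with probability $\min\{1,\rho/\rho^*\}$.
\item The candidates are used to create further births. These have intensity $(\rho-\rho^*)_+$ at clean points, and intensity $\rho$, computed in $\tilde U$, at the others.
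\end{itemize}
In the finite system we use admissible functions $r$ and $r^*$ that tend slowly to $\rho$ and $\rho^*$, with $\Lambda_1(r^*)\to\Lambda_1(\rho^*)$.

\begin{lemma}\label{couple}
The configuration $(\tilde U,\tilde Y)$ is pure and its limit is the Markov process. Moreover,
\begin{enumerate}
\item[(a)] on average at most $\big(C(d,t_0)\sqrt\eta+2(1-t_0)+o(1)\big)N$ births of either history fail to occur in the other;
\item[(b)] $\cD(\text{history of }\tilde U,\tilde Y)\leq\cD(U,Y)+N(t_1\cI_{t_1}-\cI)+o(N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Once the values of $\rho^*$ are known, each decision depends only on earlier decisions within distance 2 in $U\cup V$. By taking shortcuts, a long chain of such dependencies gives a long induced path in the square of the Poisson hypertree along which the times decrease. The expected number of these of length $j$ is at most $C^j/j!$. So the construction is a measurable rule on the limit, and its output is pure.

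By Lemma \ref{sprinkle}(ii), the local intensity of the births of $U$ is still $\rho^*$ when we are given the past of $U\cup V$. By Lemma \ref{sprinkle}(i), the candidates have local intensity $K$. The two kinds of birth therefore add up to local intensity $\rho$, and Lemma \ref{unique} shows that the limit is Markov.

Let $\d(t')$ be the density of elements that do not belong to both histories with the same label and open slots at time $t'$. Both histories have total birth rate 1. So for $t'\leq t_0$ they have the same rate of unshared births, and it is at most $\|\rho-\rho^*\|_1$ plus the rate of births of $\tilde U$ at unclean points.

Such a birth arises in one of two ways. It may use a slot at one of the elements counted by $\d$, and by Lemma \ref{unique} this happens at rate at most $dk\d/(1-t_0^{k-1})$. Or its book in $U$ may have an extra edge, and by purity this happens at rate at most $k\l\d$. Each unshared birth adds at most $kd$ elements to those counted by $\d$. Gr\"onwall's inequality and Lemma \ref{almost} now give (a). Note that the constant does not depend on the set of symbols.

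For (b), suppose that the history of $U$ were generated by $P_{r^*}$, with independent candidates. Then the output would have law exactly $P_r$. By the data processing inequality, the relative entropy of the actual output with respect to $P_r$ is at most that of the actual history of $U$ with respect to $P_{r^*}$, plus $o(N)$ for the cheap features. By \eqref{girsanov} the latter is
\[\cD(U,Y)-N\Lambda_1(\rho^*)+o(N)\leq\cD(U,Y)-N\cI+o(N).\]
Applying \eqref{girsanov} to the output gives (b).
\end{proof}

We can now bound the relative entropy of the unlabelled set. Let $\tilde\sigma$ be the colouring of $\tilde U$. Choose $\kappa$ small and $t_1$ close to 1, depending on the recoding. Then $|t_1\cI_{t_1}-\cI|\leq\e$. Also, the symbols of $\tilde Y$ nearly always describe the actual coloured neighbourhoods, so we can arrange that $H(\tilde Y|\tilde U,\tilde\sigma)\leq\e N$.

The entropy $H(\tilde\sigma|\tilde U)$ is at most the expectation of $-\log$ of the Gibbs probability of $\tilde\sigma$ on $\tilde U$. For $(U,\sigma)$ the corresponding expectation is exactly $H(\sigma|U)$. Adding or deleting an element changes this logarithm by at most a constant depending on $d$ and $z$. So by Lemma \ref{couple}(a), if $t_0$ is close to 1 and then $\eta$ is small, we have $H(\tilde\sigma|\tilde U)\leq H(\sigma|U)+\e N$.

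Finally, $\cD(U,Y)\leq\KL(U)-H(\sigma|U)$. Combining these bounds with Lemma \ref{couple}(b), the unlabelled history of $\tilde U$ has relative entropy at most $4\e N+o(N)$. By data processing, for $t<t_1$,
\begin{equation}\label{typical}
\KL(\tilde U_t\|X_{tp})\leq4\e N+o(N).
\end{equation}

\subsection{Completing the argument}

\begin{proof}[Proof of Theorem \ref{main}]
Take $t=1-\e$ and carry out the construction above in $S$. The imitation property holds uniformly over colourings with a given number of colours, since we may apply it to the worst colouring for each $n$. Apply it to finer and finer discretizations of the features for $\Omega$, separately for each value of the cheap variable. This shows that $S'$ realizes $\Omega$. We may approximate the law of that variable by one with slowly growing support, so that it is cheap for $S'$ as well.

Plant the scheme of $Y$ in $S'$, and let $U'$ be the result at time $t$. By Proposition \ref{universal} and \eqref{typical}, $U'$ has relative entropy $O(\e)N'$ with respect to $X'_{tap'}$. The colours and tags in $U'$ have the same local law as those in a random $t$-fraction of $U$. Apart from an $O(\kappa)$ fraction, the tags record the true colours on their edges. So the planted colouring has mean objective at least $(v(S)-\e')N'$, where $\e'\to0$ as $\e\to0$.

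Reveal the points of $X'$ one at a time, and couple $U'$ with $X'_{tap'}$ optimally at each step. The chain rule for relative entropy shows that the two sets then differ in $O(\sqrt\e)N'$ elements on average, as in \cite{Ma}. The same is true for $X'_{p'}$, since we may assume that $a\geq1-\e$. In both sets the degree has a second moment bounded in terms of $\l$. By the Cauchy--Schwarz inequality, their optima differ by $O(\e^{1/4})N'$ on average. Letting $\e\to0$ completes the proof.
\end{proof}

\section{Applications}

\subsection{Block models}

\begin{proof}[Proof of Theorem \ref{block}]
Regard $(X,S)$ as a finite type space, and form the block system of Lemma \ref{realize} over it, with classes large enough. It imitates $S$, since we may give each class the colour of its point.

Conversely, the statistics of a colouring of the block system depend only on the proportions of the colours in each class. Colour the points of $X$ independently according to these proportions. Two independent random images of a hypertree are disjoint with high probability, so the statistics are concentrated. Thus $S$ imitates the block system.

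By Theorem \ref{main} the two systems have the same value. The random subset of the block system can be coupled with the block model so that they differ in a vanishing proportion of their vertices and edges. This proves the first statement.

For a type space with one point, the random subset is the binomial random hypergraph. The same random colouring shows that every system imitates this block system. That proves both the existence of $v_0$ and the second statement.
\end{proof}

For independent sets we use the objective $|A|-|S[A]|$. Its maximum is the independence number, since we may delete a vertex from each edge.

\begin{proof}[Proof of Theorem \ref{sid}]
The lower bound is given by Theorem \ref{block}. For the upper bound we compare the block model with the binomial hypergraph on the same vertices, by the interpolation of \cite{BGT}. Let $Z=\sum_A\exp(z(|A|-\#\{\text{edges in }A\}))$. Adding an edge $s$ changes $\log Z$ by
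\[-\sum_{j\geq1}\frac{(1-e^{-z})^j}{j}\,\P(s\subset A_1\cap\dots\cap A_j),\]
where the $A_i$ are independent samples from the Gibbs measure.

Let $f(x)$ be the proportion of the class of $x$ that lies in this intersection. For a block edge, the probability averages to the mean of $\E_s\prod_{x\in s}f(x)$. For a uniform edge it averages to the mean of $(\E f)^k$, up to $o(1)$. By hypothesis, replacing a block edge by a uniform one therefore decreases $\E\log Z$ by at most $o(1)$. Replace all the edges, and let $z\to\infty$.
\end{proof}

\subsection{Convergence of the constants}

The arithmetic and hypergraph cases are systems, with $\l$ a constant multiple of $c^{k-1}$. For progressions this is because $\Delta_2=O(1)$. For copies of $F$, strict balance makes each $\Delta_jp^{k-j}$ polynomially small.

\begin{lemma}\label{imitate}
In each of these families, the system with parameter $n'$ imitates the one with parameter $n$, provided $n\to\infty$ and $n'/n\to\infty$.
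\end{lemma}

For $\Z_n$ we need the periodic transference theorem of Candela and Sisask \cite{CS}. We shall use it only for translation-invariant systems of forms.

\begin{theorem}\label{cs}
Fix $\e>0$ and finitely many systems of pairwise linearly independent integer linear forms. If $n$ and $n'$ are large enough primes, then for every $A\subset\Z_n$ there is $A'\subset\Z_{n'}$ in which the density of each of these systems is within $\e$ of its density in $A$.
\end{theorem}

\begin{proof}[Proof of Lemma \ref{imitate}]
For hypergraphs, pull the colouring back along a map $[n']\to[n]$ with nearly equal fibres. For vector spaces, pull it back along a linear surjection. In each case a random image of a hypertree is sent to a random image, apart from degenerate ones of probability $o(1)$.

For $\Z_n$ we must extend Theorem \ref{cs} from one set to a colouring. A hypertree statistic is a combination of averages over systems of pairwise independent forms. So any finite family of them is controlled by some Gowers norm $U^s$.

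Pass to an ultraproduct with its Loeb measure. A \emph{dual function} is the average of a product of bounded functions over the other $2^s-1$ vertices of a parallelepiped through the given point. Let $\mathcal Z$ be the $\sigma$-algebra that the dual functions generate. We use the standard fact that a bounded function has zero $U^s$ norm if and only if it is orthogonal to $\mathcal Z$ (see \cite{Sz}). Replace the colour classes by their conditional expectations on $\mathcal Z$, and round these to finitely many values. They are then all functions of a single finite-valued, $\mathcal Z$-measurable function $f$ with values in $[0,1]$.

Let $\mathcal A\subset\mathcal Z$ be the smallest $\sigma$-algebra with respect to which every dual function formed from $f$ and from bounded $\mathcal A$-measurable functions is measurable. The dual function of $g=f-\E(f|\mathcal A)$ is $\mathcal A$-measurable. So $\|g\|_{U^s}=0$, and hence $g=0$. It follows that each of our functions can be approximated in $L_2$ by a uniformly bounded polynomial in iterated dual functions of $f$.

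The moments and hypertree averages of these polynomials are combinations of averages of $f$ over translation-invariant systems of pairwise independent forms. Round $f$ randomly to a set, apply Theorem \ref{cs}, and form the same polynomials on $\Z_{n'}$. They have almost the same joint distribution and hypertree averages as before. In particular, they are close in $L_2$ to a probability vector. Colouring each point independently according to this vector gives the required colouring.
\end{proof}

\begin{proof}[Proof of Theorems \ref{szem}, \ref{turan} and \ref{ramsey}]
Fix $c$ and an objective. Take $n$ along a sequence that attains the upper limit of $v$. Take $n'$, much larger, along a sequence that attains the lower limit. Lemma \ref{imitate} and Theorem \ref{main} show that the two limits are equal. Thus $v$ converges for every objective.

For the density problems call the limit $g(c)$. The obvious coupling shows that $g$ is continuous. It tends to 1 as $c\to0$, and by \cite{CG,Sch} it tends to the dense extremal density as $c\to\infty$. Also $g<1$, since there are linearly many disjoint configurations.

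To see that $g$ is strictly decreasing, take a largest configuration-free set $A\subset X_p$, and keep each element of $X_p$ with probability $t<1$. A positive proportion of the elements lie outside $A$ and have bounded degree. Each of these has a positive probability of surviving and becoming isolated, in which case it can be added to what is left of $A$. Hence $g(tc)>g(c)$.

For the colouring problems, the limit multiplied by $c$ is non-decreasing in $c$. It is zero for small $c$, because almost all elements then lie in components that are finite hypertrees. It is positive for large $c$ by the robust colouring theorem of \cite{CG}. This gives $c^*$.
\end{proof}

\section{Concluding remarks}

The most obvious remaining problem is the exact Ramsey property. Theorem \ref{ramsey} shows that $X_p$ is Ramsey for $c>c^*$. To show that $c^*$ is the limit of the function $c(n)$ in \cite{FKSS}, it would be enough to prove that $o(N)$ monochromatic configurations can always be eliminated by slightly decreasing $p$. We have not been able to do this. Near the threshold, good colourings are expected to be rigid, so local repairs are unlikely to be enough.

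We have also not treated the interval $[n]$, whose hypergraph of progressions is not regular. We expect the argument to extend, but we have not checked the details.

Finally, the proof gives no rate of convergence, and in general no value for the limit. Theorem \ref{block} shows that the binomial random hypergraph is the worst case, and Theorem \ref{sid} gives a class of problems for which dense structure is of no help. It would be very interesting to know whether two-colouring triangles is another such problem. If it is, then $(c^*)^2$ is the average degree at which the random 3-uniform hypergraph ceases to be almost 2-colourable.

\end{document}
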